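\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\MS}{SS}

\begin{document}

\title{A characterization of heaviness in terms of Lagrangian submanifolds}
\author{Claude}
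\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact subset of a closed symplectic manifold of dimension at least four is heavy if and only if each of its neighborhoods contains a heavy closed embedded Lagrangian submanifold, and likewise for superheaviness. As applications, every such manifold contains a connected Lagrangian submanifold which is superheavy for all idempotents, and homogenized spectral invariants are given by a minimax over Lagrangian submanifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Floer theory offers two ways to show that a subset of $M$ is non-displaceable. One applies to Lagrangian submanifolds and consists in computing their Floer cohomology. The other, due to Entov and Polterovich \cite{EP06,EP09}, applies to all compact sets. For each non-zero idempotent $a$ in quantum cohomology, spectral invariants single out the $a$-heavy and the $a$-superheavy sets (see Section \ref{ss:heavy}). Superheavy sets are heavy, heavy sets are stably non-displaceable, and every $a$-superheavy set meets every $a$-heavy set.

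The first method is a special case of the second.

\begin{theorem}[Theorem 1.6 of \cite{FOOO}]\label{t:FOOO}
A closed Lagrangian submanifold with non-zero Floer cohomology, for some bounding cochain, is heavy with respect to the unit.
\end{theorem}

For general compact sets, Mak, Sun and Varolgunes found the invariant which takes the place of Lagrangian Floer cohomology.

\begin{theorem}[Corollary 3.4 and Theorem 3.5 of \cite{MSV}]\label{t:MSV}
A compact set $K$ is $a$-heavy if and only if the image of $a$ in the relative symplectic cohomology $SH_M(K;\Lambda)$ is non-zero.
\end{theorem}

They deduce that a union of two Poisson commuting non-heavy sets is not heavy, and that every involutive map has a heavy fiber. So heavy sets are plentiful in every $M$, but the ones found in this way can be very singular. The heavy Lagrangian submanifolds in the literature come from Theorem \ref{t:FOOO} or from involutive maps all of whose other fibers are displaceable, and both sources require special geometry. The rigid skeleta of \cite{Bir,TV,BSV,OS} are in general cell complexes.

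One may therefore ask whether heaviness is a wider phenomenon than the rigidity of Lagrangian submanifolds. Our main result says that it is not.

\begin{theorem}\label{t:main}
Suppose that $n\geq 2$. Let $K\subset M$ be a non-empty compact set and $U$ an open neighborhood of $K$. There is a closed embedded Lagrangian submanifold $L\subset U$, connected if $U$ is, such that the following hold for every non-zero idempotent $a$.
\begin{enumerate}[label=(\Alph*)]
\item (Section \ref{ss:A}) If $K$ is $a$-heavy, then $L$ is $a$-heavy.
\item (Section \ref{ss:B}) If $K$ is $a$-superheavy, then $L$ is $a$-superheavy.
\end{enumerate}
\end{theorem}

We assume $n\geq2$ in the three corollaries below.

\begin{corollary}
A compact set is $a$-heavy (resp.\ $a$-superheavy) if and only if each of its neighborhoods contains an $a$-heavy (resp.\ $a$-superheavy) closed embedded Lagrangian submanifold. In the heavy case the Lagrangian can be taken connected.
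\end{corollary}

\begin{proof}
Both properties pass to larger sets and to decreasing intersections \cite[Lemma 3.7]{MSV}, which gives the direction not covered by Theorem \ref{t:main}. Disjoint compact sets Poisson commute, so some component of a heavy Lagrangian is heavy.
\end{proof}

Taking $K=M$ gives a single Lagrangian which detects all heavy sets.

\begin{corollary}
$M$ contains a closed connected embedded Lagrangian submanifold which is superheavy for all non-zero idempotents. It is stably non-displaceable, and it meets every heavy set, in particular every Lagrangian as in Theorem \ref{t:FOOO}.\qed
\end{corollary}

We also obtain a formula for the homogenized spectral invariants $\mu(a;\cdot)$, that is, for the partial symplectic quasi-states of \cite{EP06}.

\begin{corollary}
For every $H\in C^\infty(M)$ we have
\[
\mu(a;H)=\inf_L\ \max_L H,
\]
where $L$ runs over the $a$-heavy closed embedded Lagrangian submanifolds.
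\end{corollary}

\begin{proof}
The inequality $\leq$ is the definition of heaviness. Let $\mu(a;H)<c'<c$. There is a function $F\leq 0$ supported in $\{H<c\}$ with $H\geq c'+F$, and necessarily $\mu(a;F)<0$. By Lemma \ref{l:nonheavy}(2), the set $\{H\leq c\}$ is $a$-heavy. Apply Theorem \ref{t:main} to it.
\end{proof}

\begin{remark}
Theorem \ref{t:main} fails for $n=1$. A theta graph which cuts $S^2$ into three discs of equal area is superheavy, but every embedded circle close to it is displaceable.
\end{remark}

The proof starts from a fine finite net of small Lagrangian tori near $K$. We turn each of their double points into seven by a finger move, and perform Lagrangian surgery \cite{Pol} at all seven with necks of equal size. The result is $L$. The key point is that a sheaf on the two branches can be moved onto the surgered Lagrangian with an arbitrarily small error. Floer complexes of a family of Hamiltonians form a sheaf on the parameter space, so this implies that Hamiltonians supported away from $L$ have almost no effect on Floer complexes supported on the tori. A Mayer--Vietoris argument passes from the tori to a neighborhood of $K$. Finally, Theorem \ref{t:MSV} turns this small scale estimate into heaviness.

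Several ideas come from earlier work. The sheaf theory is that of Tamarkin \cite{Tam} and Guillermou--Kashiwara--Schapira \cite{GKS}. Cancelling microsupport by taking cones is used throughout \cite{Gui}, and sheaves are built from Floer complexes in \cite{Vit}. Lemma \ref{l:cube} is a variant of the acyclicity criterion in \cite{Var}. The net of tori plays the role of the finite sets of cotangent fibers in \cite{ABC,GVZ}.

\begin{remark}
The Lagrangian $L$ need not be orientable, and we make no claim about its Lagrangian Floer cohomology. As in \cite{MSV}, Hamiltonian Floer theory on a general $M$ is understood through the virtual techniques of \cite{Par}.
\end{remark}

\section{Preliminary}

\subsection{Heaviness and superheaviness}\label{ss:heavy}
We follow the conventions of \cite{MSV}. Thus $\Lambda$ is the Novikov field over $\QQ$ with variable $T$, and $c(a;H)$ is the cohomological spectral invariant. Let $a\in QH(M;\Lambda)$ be a non-zero idempotent, and put $\mu(a;H)=\lim_m c(a;mH)/m$. A compact set $K$ is \emph{$a$-heavy} if $\mu(a;H)\leq\max_KH$ for all $H\in C^\infty(M)$, and \emph{$a$-superheavy} if $\mu(a;H)\geq \min_KH$ for all $H$. By \cite[Lemmas 2.10 and 2.12]{MSV}, an $a$-heavy set satisfies $c(a;H)\leq \max_KH$, and $K$ is $a$-superheavy as soon as $\mu(a;H)=0$ for all $H\leq0$ vanishing on $K$. By continuity it suffices to test those $H$ which vanish near $K$.

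We will pull Hamiltonians back from $M$ to $M\times\TT^{2d}$. By the product formula \cite[Theorem 5.1]{EP09},
\begin{equation}\label{eq:product}
c(a\otimes 1;H\circ\mathrm{pr})=c(a;H).
\end{equation}

\subsection{Floer complexes of lower semi-continuous Hamiltonians}
In this subsection $M$ is any closed symplectic manifold, and an \emph{orbit} is a contractible one-periodic orbit. For non-degenerate $G$, let $CF(G)$ be the Floer complex over $\Lambda_{\geq0}$, with all maps weighted by topological energy. We use the following facts; see \cite[Section 10]{Par}, \cite[Section 3]{Var} and \cite{AGV}.
\begin{enumerate}[label=(F\arabic*)]
\item Monotone continuation maps and their higher homotopies make $G\mapsto CF(G)$ a homotopy coherent diagram over the poset of non-degenerate Hamiltonians.
\item Modulo $\Lambda_{>0}$, all these maps count only solutions which are constant along the cylinder. If $G\leq G'$ agree near an orbit, continuation sends that orbit to itself modulo $\Lambda_{>0}$.
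\item Adding a non-negative function of time with integral $c$ does not change the complex, and the continuation map is then $T^c$.
\end{enumerate}

For a lower semi-continuous $G\colon M\times S^1\to(-\infty,\infty]$, let $\Phi(G)$ be the homotopy colimit of the $CF(G')$ with $G'<G$. We do not complete it. The functor $\Phi$ commutes with increasing suprema. Let $\chi_Z$ be $0$ on a closed set $Z$ and $+\infty$ elsewhere. The $T$-adic completion of $\Phi(\chi_Z)$ computes $SH_M(Z;\Lambda_{\geq0})$.

We have $H^*\Phi(0)=H^*(M;\Lambda_{>0})\subset QH(M;\Lambda)$. If $G\leq 0$ is smooth and $T^ca\in H^*\Phi(0)$, then by the definition of $c(a;G)$
\begin{equation}\label{eq:spectral}
T^ca \text{ vanishes in } H^*\Cone(\Phi(G)\to\Phi(0))\quad\Longrightarrow\quad c(a;G)\geq -c,
\end{equation}
and the converse holds when the inequality is strict.

The \emph{order} of a complex $C$ is $\ord C=\inf\{c\mid T^cH^*(C)=0\}$. It is subadditive in exact triangles. By (F3), if $G\leq G'$, then the cone of $\Phi(G)\to\Phi(G')$ has order at most $2\int_{S^1}\max_M(G'-G)$.

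We write $G_1*\dots*G_r$ for the Hamiltonian which runs $G_1,\dots,G_r$ in consecutive time intervals, called \emph{slots}. Each $G_i$ is reparametrized so as to vanish near the ends of its slot.

\begin{lemma}\label{l:cube}
Let $G$ and $u_1,\dots,u_r\geq0$ be smooth, and put $G_I=G+\sum_{i\in I}u_i$. Suppose that no orbit of any $G_I$ has a graph meeting all the sets $\supp u_i$. Then the total cone of the cube $\{\Phi(G_I)\}$ vanishes.
\end{lemma}

\begin{proof}
The hypothesis is stable under $C^2$-small changes of $G$. Approximating $G$ from below, we may replace $\Phi$ by $CF$ and assume that all $G_I$ are non-degenerate. The total cone is then a finitely generated free complex, so it suffices to work modulo $\Lambda_{>0}$. By (F2) it splits as a direct sum over loops $\gamma$. If $\gamma$ avoids $\supp u_i$, then on the summand of $\gamma$ all edges in direction $i$ are isomorphisms.
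\end{proof}

\begin{lemma}\label{l:MV}
\begin{enumerate}
\item Let $F\colon M\to\RR^l$ be involutive and let $f_1,f_2$ be lower semi-continuous on $\RR^l$. Fill one slot of a Hamiltonian with $f\circ F$, where $f$ is one of $\min(f_1,f_2)$, $f_1$, $f_2$, $\max(f_1,f_2)$. The resulting square of complexes is homotopy cocartesian. The same holds if $f\circ F$ is added at all times, provided that smooth approximations of the Hamiltonian conserve $F$.
\item Let $\zeta\geq0$ be smooth with zero set $Z$. Suppose that one slot of $G$ is $\chi_Z$ and that the others are smooth. Then the conclusion of Lemma \ref{l:cube} holds if, for some $\delta>0$, its hypothesis holds whenever $\chi_Z$ is replaced by a smooth function of $\zeta$ and only orbits lying in $\{\zeta\leq\delta\}$ during that slot are considered. Here the flows of the $u_i$ are assumed to preserve $\zeta$ during the slot.
\end{enumerate}
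\end{lemma}

\begin{proof}
(1) By approximation from below, we may assume that everything is smooth and that $\{f_1<f_2\}$ and $\{f_1>f_2\}$ have disjoint closures. Since $F$ is conserved, no orbit meets both. Apply Lemma \ref{l:cube}.

(2) Write $\chi_Z=\sup_j j\zeta$. Add one more direction to the cube, given by $u_0=\beta(\zeta)$ in that slot, where $\beta\geq0$ equals $1$ near $0$ and vanishes on $[\delta,\infty)$. For each $j$ the larger cube is acyclic by Lemma \ref{l:cube}. In the limit, the new direction is multiplication by $T$. So $T$ acts invertibly on the original total cone, which has finite order.
\end{proof}

\begin{lemma}\label{l:nonheavy}
Let $A$ be a compact set which is not $a$-heavy.
\begin{enumerate}
\item For some $c_0$, the class $T^{c_0}a$ lies in $H^*\Phi(0)$ and its image in $H^*\Phi(\chi_A)$ is divisible by every power of $T$. The same holds with $0*\chi_A$ in place of $\chi_A$.
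\item We have $\mu(a;H)=0$ for every $H\leq0$ supported in the interior of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem \ref{t:MSV}, some $T^{c_0}a$ vanishes in $SH_M(A;\Lambda_{\geq0})$. It then vanishes in $\Phi(\chi_A)$ modulo every power of $T$, which is the first claim. For the second, let $A=\{\zeta=0\}$ and choose $\delta>0$ such that $A'=\{\zeta\leq\delta\}$ is not $a$-heavy. By Lemma \ref{l:MV}(2), the map $\Phi(0*\chi_A)\to\Phi(0*\chi_A+\chi_{A'})$ is an isomorphism. Its target receives a map from $\Phi(\chi_{A'})$, to which the first claim applies.

(2) By Lemma \ref{l:cube}, the cone of $\Phi(H)\to\Phi(0)$ maps isomorphically to the cone of $\Phi(\chi_A+H)\to\Phi(\chi_A)$. The latter has finite order, so $T^{c_0}a$ vanishes in it. By \eqref{eq:spectral} we get $c(a;H)\geq -c_0$, and the same bound holds for all $mH$.
\end{proof}

\subsection{The Tamarkin category}
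We refer to \cite{KS,GS} for sheaves, and to \cite{KSZ} for unbounded complexes. The coefficient field is $\kk=\QQ$. For a manifold $X$, let $\cT(X)$ be the Tamarkin category, realized as the sheaves on $X\times\RR_t$ which are fixed by convolution $\star$ with $\kk_{\{t\geq0\}}$. An object $Y$ has a closed reduced microsupport $\MS(Y)\subset T^*X$. It has translates $Y\{c\}$ in the $t$-direction, and natural maps $\tau_c\colon Y\to Y\{c\}$ for $c\geq0$. Put
\[
\ord Y=\inf\{c\mid\tau_c=0\},\qquad \VV Y=\bigoplus_{c\in\RR,\,j\in\ZZ}Y\{c\}[j].
\]
The object $\VV Y$ has the same microsupport and order as $Y$, and it does not change if $Y$ is translated or shifted.

For a lower semi-continuous function $f$ write $\kk_f=\kk_{\{t\geq f\}}$, and for closed $Z\subset X$ write $\kk_Z^+=\kk_{\chi_Z}$. Where $f$ is smooth, $\MS(\kk_f)$ is the graph of $df$. Where $f$ is Lipschitz, $\MS(\kk_f)$ is bounded by the Lipschitz constant. For continuous $f,g$ we have
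\begin{equation}\label{eq:hom}
\Hom(\kk_f,\kk_g[j])=H^j_{\{f\leq g\}}(X;\kk),
\end{equation}
and composition is the cup product.

By \cite{GKS}, a compactly supported Hamiltonian isotopy $\varphi$ of $T^*X$ induces an autoequivalence $K_\varphi$ of $\cT(X)$. It commutes with the $\tau_c$ and moves microsupports by $\varphi$. We need Tamarkin's separation theorem in the following form.

\begin{lemma}\label{l:sep}
If $\MS(Y)$ and $\MS(Y')$ are disjoint and one of them is compact, then $\Hom(Y,Y')=0$.
\end{lemma}

\begin{proof}
Choose $H\in C_c^\infty(T^*X)$ equal to $1$ near the compact set and to $0$ near the other. The kernel of the flow of $H$ extends any morphism $Y\to Y'$ to a morphism between families over $\RR_s$. One family is constant, and the other consists of the translates by $s$. After a shear in $(s,t)$, the morphism has the form $\mathrm{pr}^*Y\star\kk_{\{t\geq\pm s\}}\to\mathrm{pr}^*Y'$. It vanishes by adjunction, because $\mathrm{pr}_!\,\kk_{\{t\geq\pm s\}}=0$. Restrict to $s=0$.
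\end{proof}

\begin{definition}
For open $\mathcal U\subset T^*X$, we write $Y\simeq_{\mathcal U}Y'$ if $Y$ and $Y'$ are joined by a finite zigzag of morphisms whose cones have no microsupport in $\mathcal U$. We call $Y'$ a \emph{modification} of $Y$ \emph{in} $\mathcal U$ if they are joined by a finite zigzag whose cones have finite order and compact microsupport contained in $\mathcal U$. The sum of these orders is the \emph{cost}.
\end{definition}

\begin{lemma}\label{l:transport}
Suppose that $Y\simeq_{\mathcal U}Y_0$, and let $Y_0'$ be a modification of $Y_0$ in $\mathcal U$. Then $Y$ has a modification $Y'$ in $\mathcal U$, of the same cost, with $Y'\simeq_{\mathcal U}Y_0'$. Thus $\MS(Y')$ equals $\MS(Y_0')$ inside $\mathcal U$ and $\MS(Y)$ outside.
\end{lemma}

\begin{proof}
It suffices to treat one step, in which $Y_0'$ is the cone of a map $S\to Y_0$ or the fiber of a map $Y_0\to S$. By Lemma \ref{l:sep}, the functors $\Hom(S,-)$ and $\Hom(-,S)$ invert all morphisms in the zigzag from $Y_0$ to $Y$. So the map passes along this zigzag, and the resulting cones are related by $\simeq_{\mathcal U}$.
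\end{proof}

\begin{lemma}\label{l:germ}
Let $\Sigma\subset X$ be finite, and take coordinates centered at a point outside $\Sigma$. Let $\varphi$ be as above, and suppose that $\varphi(T_\Sigma^*X)$ agrees with the graph of $dh$ near the origin of $T^*\RR^d$. After composing $\varphi$ with a generic small Hamiltonian diffeomorphism which is the identity near the origin, we have $\VV K_\varphi\kk_\Sigma^+\simeq_{\mathcal U}\VV\kk_h$ for some neighborhood $\mathcal U$ of the origin.
\end{lemma}

\begin{proof}
Over a small ball, $Y=K_\varphi\kk_\Sigma^+$ is a simple sheaf along a Legendrian lift of $\varphi(T^*_\Sigma X)$. Let $(0,t_0)$ be the front projection of the point lying over the origin. By general position, no other point of the Legendrian projects to $(0,t_0)$. Choose a non-constant affine function $\ell$ with $\ell(0)=t_0$. For small $\delta$, and over a much smaller ball, the front meets the strip $\{|t-\ell|\leq\delta\}$ only in the graph of $h+c$, which lies in the interior of the strip.

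Let $\mathcal U$ avoid the graph of $d\ell$ and the other sheets. The parts of $Y$ below and above the strip have no microsupport in $\mathcal U$, and neither do the $\kk_{\ell\pm\delta}$. Modulo these objects, $Y$ is a shift of $\kk_{h+c}$.
\end{proof}

\section{Proof of results}

From now on $n\geq2$ and $d=4n+4$.

\subsection{A surgery}
Write $\RR^d=\RR^n\times\RR^{d-n}$, with coordinates $(q,u)$ and dual coordinates $(p,v)$. Put $I_\delta=(-\delta,\delta)^{d-n}$.

\begin{lemma}\label{l:move}
Let $g_1,g_2$ be Lipschitz functions on an open set $O\subset\RR^n$. Let $Q\subset O$ be a compact oriented PL submanifold with boundary, of codimension $j-1$, such that $g_1\leq g_2$ on $\partial Q$. Let $b\colon\kk_{g_1}\to\kk_{g_2}[j]$ correspond under \eqref{eq:hom} to the class dual to $\partial Q$. Then the pullback of $\kk_{g_1}[1]\oplus\kk_{g_2}[j]$ to $O\times I_{4\delta}$ has a modification whose restriction to $O\times I_\delta$ is the pullback of $\Cone(b)$.
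\end{lemma}

\begin{proof}
Put $Q'=Q\times\overline{I_{2\delta}}$. Choose Lipschitz functions $g_2\leq g_3\leq g_4$ on $O\times I_{4\delta}$ which agree outside a compact set, such that $g_3=g_2$ on $O\times I_\delta$, $g_1\leq g_3$ on $\partial Q'$, and $g_1\leq g_4$ on $Q'$. Then $\partial Q'$ defines a map $b'\colon\kk_{g_1}\to\kk_{g_3}[j]$ which restricts to the pullback of $b$. Its composite with $\kk_{g_3}[j]\to\kk_{g_4}[j]$ vanishes, since $\partial Q'$ bounds inside $\{g_1\leq g_4\}$. We obtain morphisms
\[
\Cone(b')\longrightarrow\kk_{g_1}[1]\oplus\kk_{g_4}[j]\longleftarrow\kk_{g_1}[1]\oplus\kk_{g_2}[j].
\]
Their cones are shifts of $\kk_{\{g_3\leq t<g_4\}}$ and $\kk_{\{g_2\leq t<g_4\}}$, which have compact microsupport and finite order.
\end{proof}

\begin{proposition}\label{p:model}
There are a connected embedded Lagrangian $N\subset T^*\RR^n$, equal to $\{p=0\}\cup\{p=2q\}$ outside a compact set, and a modification $Y$ of $\VV(\kk_0\oplus\kk_{|q|^2})\in\cT(\RR^d)$, such that
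\[
\MS(Y)\cap\{u=0\}\subset\{(q,p)\in N\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: two functions.} Write $q=(y,z)\in\RR\times\RR^{n-1}$, and put $q_i=(i,0)$ for $i=1,\dots,7$. Let $\kappa\colon\RR\to\RR$ be smooth and even, with $\kappa=0$ on $[-1,1]$, $\kappa''>0$ elsewhere, and $\kappa(p)=p^2/4$ for large $|p|$. Its Legendre transform $\rho$ has a corner at $0$, satisfies $\rho(r)\geq|r|$, and equals $r^2$ for large $|r|$.

Choose a continuous function $\phi(y)$ which equals $\rho(y-i)$ near $i=1,3,5,7$, equals $2-\rho(y-i)$ near $i=2,4,6$, and equals $y^2$ for large $|y|$. We require that $\phi$ is smooth with $|\phi'|>1$ away from these seven points. Put
\[
f(q)=\phi(y)+\rho(|z|).
\]
The graph of $df$, completed by vertical pieces over the corners, is a smooth Lagrangian $\Gamma_f$, the product of one in $T^*\RR$ and one in $T^*\RR^{n-1}$. Its intersection with $\{|p|<1\}$ consists of the open unit discs in the fibers over the $q_i$.

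Choose $\nu\colon[0,\infty)\to\RR$ with $\nu=0$ on $[1/4,\infty)$ and $0\leq\nu'<1/2$ on $(0,\infty)$, such that the graph of $\nu'$ together with $\{0\}\times[1/2,\infty)$ is a smooth curve. Put $c=-\nu(0)\in(0,1/8]$ and
\[
\lambda(q)=\sum_{i=1}^7(-1)^i\nu(|q-q_i|),\qquad D_i=\{q=q_i,\ |p|<1/2\}.
\]
Then $\MS(\kk_\lambda)$ is contained in the union of the graph of $d\lambda$ over $\RR^n\setminus\{q_i\}$ and the closed discs $\overline{D_i}$. Fix $R\geq8$ such that $f\geq3$ outside $(-R,R)^n$, and let $W=(-R-2,R+2)^n$.

\emph{Step 2: the Lagrangian.} Each factor of $\Gamma_f$ is the image of the corresponding factor of $\{p=2q\}$ under a Hamiltonian isotopy with bounded Hamiltonian and bounded vector field. For the first factor this holds because $\phi=y^2$ at both ends. For the second we use the flow of $\kappa(|p_z|)-|p_z|^2/4$. Cut off the sum of these Hamiltonians at a very large radius. The resulting isotopy takes $\{p=2q\}$ to a Lagrangian $\Gamma$ which equals $\Gamma_f$ over $W$ and has $|p|\geq1$ elsewhere. Define
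\[
N=\operatorname{graph}\big(d\lambda|_{\RR^n\setminus\{q_i\}}\big)\ \cup\ \Big(\Gamma\setminus\bigcup_iD_i\Big).
\]
The first piece lies in $\{|p|<1/2\}$ and the second in $\{|p|\geq1/2\}$. They join smoothly along the spheres $\partial D_i$ by the choice of $\nu$. So $N$ is embedded and connected.

\emph{Step 3: the finger move.} Let $\mathcal A=\kk_{\beta(u)\lambda(q)}$, where $\beta$ is a cut-off function equal to $1$ on $I_1$. This is a modification of $\kk_0$, since both objects map to $\kk_{\max(0,\beta\lambda)}$.

Multiply the Hamiltonian of Step 2 by $\beta(u)$ and by a cut-off in $v$ at a very large radius. Let $\mathcal B$ be the image of $\kk_{|q|^2}$ under the resulting isotopy. Over $\RR^n\times I_1$ its microsupport is $\Gamma\times\{v=0\}$. Over $W\times I_1$ its front is the graph of $f+\mathrm{const}$, and it has stalks $0$ below the front and $\kk$ above. Hence it is a translate of $\kk_f$ there.

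Choose a smooth $g\geq|q|^2$, equal to $|q|^2$ outside a compact set, whose graph lies above the front wherever $\mathcal B$ differs from $\kk_{|q|^2}$. The restriction maps $\mathcal B\to\kk_g\leftarrow\kk_{|q|^2}$ show that $\mathcal B$ is a modification of $\kk_{|q|^2}$. It remains to remove the seven discs from the microsupport of $\VV(\mathcal A\oplus\mathcal B)$.

\emph{Step 4: two cancellations.} Consider the PL ball
\[
\Omega=\big(([-R,2]\cup[4,6])\times[-R,R]^{n-1}\big)\cup\big([-R,6]\times[R,R+1]\times[-R,R]^{n-2}\big)\subset W.
\]
Its boundary lies in the union of the hyperplanes $y=2,4,6$ and the complement of $(-R,R)^n$. Since $\nu(r)-\nu(0)\leq\rho(r)$, we have $\lambda+c\leq f-2$ on $\partial\Omega$. Both sides vanish at $q_2,q_4,q_6$. So $\partial\Omega$ defines
\[
b_1\colon\kk_{\lambda+c}\to\kk_{f-2}[1]\quad\text{over }W.
\]
The points $q_1,q_5$ are joined by an arc in the interior of $\Omega$, and $q_3,q_7$ by an arc in $W\setminus\Omega$. This is where $n\geq2$ is essential. Let $\alpha$ be the union of the two arcs. Both $f$ and $\lambda-c$ vanish on $\partial\alpha$, so $\partial\alpha$ defines
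\[
b_2\colon\kk_f\to\kk_{\lambda-c}[n]\quad\text{over }W\setminus\partial\Omega.
\]

We claim that $\MS(\Cone b_1)$ misses $D_i$ for even $i$, and that $\MS(\Cone b_2)$ misses $D_i$ for odd $i$. Near $D_i$, the microsupports of the source and the target lie in the conormal of the point $(q_i,0)\in\RR^n\times\RR$. By \cite[Proposition 6.6.1]{KS} and the connectedness of $D_i$, it suffices to check that the map is an isomorphism on microlocal stalks at $p=0$. For $\kk_g$, this stalk is the germ of $R\Gamma_{\{g\geq0\}}\kk$ at $q_i$, and the map acts by cup product.

In both cases the source function has a strict local minimum with value $0$, so its stalk is $\kk\cdot1$. For even $i$ the target function is $\rho(|z|)-\rho(y-i)$. Its stalk is one-dimensional, generated in degree $1$ by the class of $\{y=i\}$. For odd $i$ the target function has a strict local maximum with value $0$. Its stalk is generated in degree $n$ by the class of the point. In each case the generator is, up to sign, the image of $1$. This proves the claim.

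The operation $\VV$ absorbs the constants and degree shifts above. By Lemmas \ref{l:move} and \ref{l:transport}, we can therefore modify $\VV(\mathcal A\oplus\mathcal B)$ so that over $W\times I_{1/4}$ it is equivalent to the pullback of $\VV\Cone(b_1)$. The map $b_1$ vanishes away from $\partial\Omega$. So over $(W\setminus\partial\Omega)\times I_{1/4}$ the new object is still equivalent to $\VV(\kk_\lambda\oplus\kk_f)$. Apply the same two lemmas there to $b_2$. The result $Y$ has none of the discs $D_i$ in its microsupport over $u=0$.
\end{proof}

The dilation $(q,u,t)\mapsto(sq,su,s^2t)$ preserves $\kk_0$ and $\kk_{|q|^2}$. So Proposition \ref{p:model} also holds for $sN$, by a modification which takes place in an arbitrarily small neighborhood of the origin and has arbitrarily small cost as $s\to0$.

\subsection{A test object}\label{ss:test}
Let $P_1,\dots,P_l\subset M$ be closed connected embedded Lagrangians whose union has only transverse double points. Assume the following.
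\begin{enumerate}
\item[$(*)$] For each double point $e\in P_i\cap P_j$, there is a Hamiltonian isotopy from $P_i$ to $P_j$ through Lagrangians containing $e$.
\end{enumerate}
At each double point choose a Darboux chart in which the branches are $\{p=0\}$ and $\{p=2q\}$. For small $s$, replacing the branches by $sN$ gives a closed embedded Lagrangian $L_s$. It is connected if $\bigcup P_i$ is.

We now put the $P_i$ into one family. Take the graph with a vertex for each $P_i$ and an edge for each double point, and thicken it to an open three-dimensional handlebody $X_0$. Along each handle run the isotopy from $(*)$, generated by Hamiltonians of mean zero. Choose functions $h_1,\dots,h_{4n+1}$ of mean zero which embed $M$ in $\RR^{4n+1}$. For $w$ in a small ball $D\subset\RR^{4n+1}$, follow the isotopies by the composition of the time $w_i$ flows of the $h_i$.

We obtain a family of Lagrangians $P_x$ parametrized by the $d$-manifold $X=X_0\times D$. It contains the $P_i$ at a finite set $\Sigma\subset X$. Locally on $X$, the family is induced by Hamiltonian diffeomorphisms $\varphi_x$, which are defined up to right multiplication by a fixed one. Thus $d\varphi_x\circ\varphi_x^{-1}$ is generated by a global $1$-form $\vartheta$ on $X$ with values in functions of mean zero. Put
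\[
C=\{(x,-\vartheta_x(z))\mid z\in P_x\}\subset T^*X,\qquad \pi(x,-\vartheta_x(z))=z .
\]
By the choice of the $h_i$, for small $D$ the set $C$ is a submanifold of dimension $d+n$, it is proper and submersive over $X$, and $\pi\colon C\to M$ is a submersion. The graph of $\pi$ is the Lagrangian movie of the family, so the canonical form restricts on $C$ to $\pm\pi^*\omega$. The sign depends on conventions, and we choose the charts above accordingly. Hence $C$ is coisotropic, and its leaves are the components of the fibers of $\pi$.

\begin{proposition}\label{p:test}
Let $\varepsilon>0$. For all small $s$, there is an object $Y_0\in\cT(X)$, supported over a compact set and containing $\kk^+_\Sigma$ as a direct summand, which has a modification $Y$ of cost less than $\varepsilon$ with
\[
\MS(Y)\cap C\subset\pi^{-1}(L_s).
\]
\end{proposition}

\begin{proof}
The Lagrangian $T^*_\Sigma X$ is transverse to $C$, and its reduction is $\bigcup P_i$. Each double point has two preimages in $T_\Sigma^*X\cap C$, and by $(*)$ they lie on one leaf. Every vector field tangent to the leaves is induced by a Hamiltonian vanishing on $C$, and the leaves have dimension at least two. So there is a compactly supported Hamiltonian isotopy $\psi$ which preserves each leaf and exchanges the two preimages of every double point. Put
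\[
Y_0=\VV\big(\kk^+_\Sigma\oplus K_\psi\kk_\Sigma^+\big).
\]

Let $o$ be one of these preimages. Both $T_\Sigma^*X$ and $\psi(T_\Sigma^*X)$ pass through $o$, and they reduce to different branches. Choose Darboux coordinates at $o$ in which $C=\{u=0\}$ and $\pi=(q,p)$. Let $h$ be $0$ or $|q|^2$. A Lagrangian through $o$ which is transverse to $C$ and reduces to the graph of $dh$ is the graph of $dS(q,u)$, with $S(q,0)=h(q)$. A cut-off of $S-h$ generates an isotopy which preserves each leaf and relates the two graphs near $o$. We use this once to adjust the coordinates and once to adjust $\psi$. The two Lagrangians are then the graphs of $0$ and of $d|q|^2$ near $o$.

The Darboux chart at $o$ is carried to a standard cotangent chart by a compactly supported Hamiltonian diffeomorphism. After applying it, Lemma \ref{l:germ} shows that $Y_0\simeq_{\mathcal U}\VV(\kk_0\oplus\kk_{|q|^2})$ for a small neighborhood $\mathcal U$ of $o$. We take these neighborhoods pairwise disjoint, and transport the rescaled modification of Proposition \ref{p:model} into each of them by Lemma \ref{l:transport}. The total cost tends to $0$ with $s$.

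Inside the neighborhoods, the inclusion holds by Proposition \ref{p:model}. Outside them, $\MS(Y_0)\cap C$ projects to a compact part of $\bigcup P_i$ which contains no double point, and so it projects into $L_s$ for small $s$.
\end{proof}

\subsection{From sheaves to Floer complexes}
From now on, $\Phi$ denotes Floer complexes on $M\times\TT^{2d}$. Hamiltonians on $M$ are silently pulled back. By \eqref{eq:product} this changes no spectral invariant, and the product of a non-heavy set with $\TT^{2d}$ is non-heavy. Write $(x,\xi)\in\TT^d\times\TT^d$ for the coordinates on the torus.

Let $P\subset M$ be closed, let $B$ be a smooth Hamiltonian on $M$, and let $G_x$ be a smooth family of Hamiltonians on $M$ with $x\in\TT^d$. Let $H_0\leq H_1$ be smooth functions on $M$, and put $A=\supp H_0\cup\supp H_1$. For a lower semi-continuous function $f(x)$, define
\[
\Psi(f)=\Cone\big(\Phi(B*\chi_P*G_x*H_0+f)\to\Phi(B*\chi_P*G_x*H_1+f)\big).
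\]
Its order is bounded independently of $f$.

\begin{lemma}\label{l:floersheaf}
There is an object $F\in\cT(\TT^d)$ with $\RHom(\kk_f,F)\cong\Psi(f)^\vee$ naturally in $f$, where $\vee$ is the $\QQ$-linear dual. Its microsupport lies in the compact set
\[
\Big\{\Big(x,-\int_\gamma d_xG_x\Big)\ \Big|\ \gamma\text{ is a trajectory of $G_x$ from $P$ to $A$}\Big\}.
\]
\end{lemma}

\begin{proof}
The coordinate $x$ is conserved. By Lemma \ref{l:MV}(1), the functor $\Psi$ takes squares of minima and maxima to cocartesian squares. It commutes with increasing suprema, and $\Psi(+\infty)=0$ by (F3) and the bound on the order.

For fixed $c$, the sets $\{c\leq t<f\}$ with $f\geq c$ are the open sets of a topology on $\TT^d\times[c,\infty)$. The properties just listed imply that $f\mapsto\Cone(\Psi(c)\to\Psi(f))^\vee$ is a sheaf for this topology. Such sheaves are the objects of $\cT(\TT^d)$ supported in $\{t\geq c\}$; see \cite[Sections 3.5 and 5.2]{KS}. After a shift, we obtain $F_c$ with $\RHom(\kk_f,F_c)=\Psi(f)^\vee$ for $f\geq c$.

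For $c'<c$ we have $F_c=R\Gamma_{\{t\geq c\}}F_{c'}$. So over $\{t>c\}$ the cone of $F_c\to F_{c'}$ is pulled back from $\TT^d$. Such sheaves receive no maps from $\kk_f$ when $f>c$. Hence the colimit $F$ of the $F_c$ as $c\to-\infty$ has the required property.

Now let $f$ be smooth, and suppose that $(x_0,df(x_0))$ is outside the set in the statement. Let $b\geq0$ be a $C^1$-small bump function supported near $x_0$. Apply Lemma \ref{l:MV}(2) to the increments $b$ and $H_1-H_0$. An orbit meeting both supports would leave the second slot near $P$ and follow a trajectory $\gamma$ of $G_x$ to a point of $A$. Since the orbit is contractible, its total displacement in $\xi$ vanishes. This means that $-\int_\gamma d_xG_x$ equals $df(x)$ or $d(f+b)(x)$, which is impossible.

Therefore $\RHom(\kk_{\{f\leq t<f+b\}},F)=0$. Letting $b$ shrink, we find that the stalk of $R\Gamma_{\{t\geq f\}}F$ at $(x_0,f(x_0))$ vanishes. By the definition of the microsupport, this proves the bound.
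\end{proof}

\begin{proposition}\label{p:tori}
Let $P_1,\dots,P_l$ be as in Section \ref{ss:test}, and let $\varepsilon>0$. The following holds for all small $s$. Let $P$ be a Lagrangian, and let $G$ be a Hamiltonian of mean zero whose time-one map takes $P$ to some $P_i$. Then for all smooth $B$, and all $H_0\leq H_1$ supported in $M\setminus L_s$,
\[
\ord\Cone\big(\Phi(B*\chi_P*G*H_0)\to\Phi(B*\chi_P*G*H_1)\big)\leq\varepsilon .
\]
\end{proposition}

\begin{proof}
Take $Y_0$ and $Y$ from Proposition \ref{p:test}, with cost less than $\varepsilon'=\varepsilon/(d+1)$. All objects in the zigzag between them are supported over a compact set $E\subset X$. Since $A$ is disjoint from $L_s$, there is $\delta>0$ such that $\MS(Y)$ remains disjoint from $\pi^{-1}(A)$ after adding covectors of norm at most $\delta$.

Let $\widetilde X$ be the universal cover of the component of $X$ containing the point of $\Sigma$ which corresponds to $P_i$. Let $x_0$ be a lift of that point. The space $\widetilde X$ is a thickened tree, so it is contractible. Hence there is a smooth family of Hamiltonians $G_x$ of mean zero, for $x\in\widetilde X$, with $G_{x_0}=G$, whose time-one maps have derivative generated by $\vartheta$. These maps take $P$ to $P_x$. For a trajectory $\gamma$ of $G_x$ ending at $z$, the usual variation formula gives $\int_\gamma d_xG_x=\vartheta_x(z)$.

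Fix $h>2\max(H_1-H_0)$. Choose a smooth $f\geq0$ on $\widetilde X$ with $f(x_0)=h$, which decays so slowly along the tree that $|df|\leq\delta$ over $E$, and whose support meets the preimage of $E$ in a compact set. Pull the zigzag back to $\widetilde X$ and convolve it fiberwise with $\kk_{\{0\leq t<f\}}$. We obtain objects $Y_0'$ and $Y'$ supported over a compact set, with the following properties:
\begin{itemize}
\item $Y'$ is a modification of $Y_0'$ of cost less than $\varepsilon'$;
\item $Y_0'$ contains $\kk_{\{x_0\}\times[0,h)}$ as a direct summand;
\item $\MS(Y')$ is disjoint from the lift of $\pi^{-1}(A)$.
\end{itemize}
The last property holds because $Y'$ is the fiber of a map from the pullback of $Y$ to its translate by the function $f$.

Embed a neighborhood of this compact set in $\TT^d$, with $x_0$ at any prescribed point. After shrinking the neighborhood, extend the family $G_x$ to all of $\TT^d$. Let $F$ be the sheaf of Lemma \ref{l:floersheaf}. Over the neighborhood, $\MS(F)$ lies in the lift of $\pi^{-1}(A)$. By Lemma \ref{l:sep}, there are no maps to $F$ from any translate or shift of $Y'$. By the long exact sequences of the zigzag, $\tau_{\varepsilon'}$ acts by zero on maps to $F$ from translates and shifts of $Y_0'$, and hence of its summand $\kk_{\{x_0\}\times[0,h)}$.

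This says that $T^{\varepsilon'}$ annihilates the cohomology of the cone of $T^h$ acting on $\Psi(\chi_{\{x_0\}})$. As $T^h$ annihilates $H^*\Psi(\chi_{\{x_0\}})$, this group embeds in the cohomology of that cone. So it is annihilated by $T^{\varepsilon'}$.

The complex $\Psi(\chi_{\{x_0\}})$ depends only on $G_{x_0}=G$. We may therefore pass to the constant family $G$, for which we have now proved the bound at every point of $\TT^d$. By Lemma \ref{l:MV}(1) and continuity, $Z\mapsto\Psi(\chi_Z)$ gives the sections over compact sets of a sheaf of $\Lambda_{\geq0}$-complexes on $\TT^d$; see \cite[Section 7.3.4]{Lur}. Its cohomology sheaves are annihilated by $T^{\varepsilon'}$. By the hypercohomology spectral sequence, its complex of global sections $\Psi(0)$ has order at most $(d+1)\varepsilon'$.
\end{proof}

\subsection{From tori to a neighborhood of $K$}
Let $K\subset U$ be as in Theorem \ref{t:main}. For a function $g$, write $g^{*m}$ for the concatenation of $m$ copies of $g$. It is a time reparametrization of $mg$, so it has the same spectral invariants.

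\begin{proposition}\label{p:key}
There are $h>0$ and a smooth $g\colon M\to[0,h]$, equal to $h$ on $K$, with the following property. For every $\eta>0$ there is a closed embedded Lagrangian $L\subset U$, connected if $U$ is, such that the total cone of the square
\[
\begin{array}{ccc}
\Phi(B_0*H_0)&\longrightarrow&\Phi(B_0*H_1)\\
\downarrow&&\downarrow\\
\Phi(B_1*H_0)&\longrightarrow&\Phi(B_1*H_1)
\end{array}
\]
has order less than $m\eta$. Here $m\geq1$ is arbitrary, $(B_0,B_1)$ is either $(-g^{*m},0)$ or $(0,g^{*m})$, and $H_0\leq H_1$ are any smooth functions supported in $M\setminus L$.
\end{proposition}

\begin{proof}
\emph{Step 1: choices.} Cover $K$ by the interiors of finitely many closed Darboux balls in $U$, whose charts extend slightly. If $U$ is connected, arrange that the interiors have connected union. Fix a small $r>0$. A \emph{small torus} is a product of circles of radius $r$ in one of these charts, within distance $O(r)$ of the ball.

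Suppose that two small tori meet. On a ball of radius $O(r)$, the transition map between their charts is isotopic to the identity through symplectic embeddings with images of size $O(r)$: rescale it to its linear part, and use that the symplectic group is connected. So for small $r$ the two tori are Hamiltonian isotopic inside a contractible set. A path of points on the moving torus, from an intersection point $e$ to itself, is then a contractible loop. It is the orbit of $e$ under a loop of Hamiltonian diffeomorphisms, and composing with the inverse loop gives $(*)$. The same argument applies to small Hamiltonian perturbations of small tori.

Choose polydiscs $W_1,\dots,W_J$ of radius $r/2$, centered in the Darboux balls, whose interiors cover $K$. Choose functions $g_j\geq0$ supported in the interiors of the $W_j$, such that $g=\sum g_j$ is at most $h$ and equals $h$ on $K$. After scaling down $h$ and the $g_j$, the following holds. Every time-one trajectory of a partial sum $\pm(g_1+\dots+g_i)$ which meets $\supp g_j$ ends in $W_j$.

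Use coordinates centered at $W_j$. For $v\in[0,2r]$, let $D_v\subset\mathbb C$ be the closed disc with center $v$ and radius $r$. For $v\in[0,2r]^n$, let $P_{j,v}=\partial D_{v_1}\times\dots\times\partial D_{v_n}$.

Let $\varepsilon>0$. Take a fine finite net among the tori $P_{j,v}$. If $U$ is connected, add finitely many small tori so that the union is connected, and remains so under small Hamiltonian perturbations. Perturb the tori into general position, and call them $P_1,\dots,P_l$. We may assume that each $P_{j,v}$ is taken to some $P_i$ by a Hamiltonian $G$ of mean zero with $\int\max|G|\leq\varepsilon$. Let $L=L_s\subset U$ be given by Proposition \ref{p:tori}.

\emph{Step 2: one increment.} We pass from $B_0$ to $B_1$ in $mJ$ steps, each changing one slot by one $g_j$. We order the steps so that the slots after the one being changed are zero, and so that this slot always holds a partial sum. By subadditivity, it suffices to bound the order of the total cone for one step $B\leq B'$.

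Use the free time before the last slot to insert two more slots. For closed $Z\subset M$, let $\Theta(Z)$ be the total cone of the square formed by the $\Phi(B*\chi_Z*0*H_i)$ and the $\Phi(B'*\chi_Z*0*H_i)$. We must bound $\ord\Theta(M)$.

Replacing $0$ by $G$ in the third slot changes the order of a cone in the $H$-direction by at most $2\varepsilon$, by (F3). So Proposition \ref{p:tori} gives
\begin{equation}\label{eq:torus}
\ord\Theta(P_{j,v})\leq 6\varepsilon\qquad\text{for all }v\in[0,2r]^n .
\end{equation}
An orbit which meets the support of $B'-B$ enters the next non-trivial slot at a point of $W_j$. Hence Lemmas \ref{l:cube} and \ref{l:MV}(2) give
\begin{equation}\label{eq:excision}
\Theta(Z)=0\ \text{ if }Z\cap W_j=\emptyset,\qquad \Theta(M)\cong\Theta(Z)\ \text{ if }W_j\subset\operatorname{int}Z .
\end{equation}

\emph{Step 3: filling in the circles.} Let $\Delta\subset\mathbb C$ be the closed disc with center $0$ and radius $4r$. Fix $k$ and $v_1,\dots,v_{k-1}$. For closed $S\subset \Delta$, write
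\[
\Theta_S=H^*\Theta\big(\partial D_{v_1}\times\dots\times\partial D_{v_{k-1}}\times S\times \Delta^{n-k}\big).
\]
We claim that if $T^b$ annihilates $\Theta_{\partial D_v}$ for all $v\in[0,2r]$, then $T^{2b}$ annihilates $\Theta_\Delta$.

Put $D_v'=\Delta\setminus\operatorname{int}D_v$. For fixed $v$, the sets corresponding to $D_v$ and $D_v'$ are preimages under one involutive map. By Lemma \ref{l:MV}(1), the restriction map
\[
(r_v,r_v')\colon\Theta_\Delta\to\Theta_{D_v}\oplus\Theta_{D_v'}
\]
has kernel and cokernel annihilated by $T^b$. Let $\sigma\in\Theta_\Delta$. For each $v$ there is a class $\sigma_v$ with
\[
r_v(\sigma_v-T^b\sigma)=0,\qquad r_v'(\sigma_v)=0,
\]
and $T^b\sigma_v$ is uniquely determined by these conditions. Since $\Phi$ commutes with increasing suprema, a class which vanishes on a closed subset of $\Delta$ vanishes on a closed neighborhood of it. So the same $\sigma_v$ works for all nearby parameters, and $T^b\sigma_v$ is independent of $v$.

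By \eqref{eq:excision}, we have $\Theta_{D_0'}=0$ and $\Theta_{D_{2r}}=0$. We can therefore take $\sigma_0=T^b\sigma$ and $\sigma_{2r}=0$. This gives $T^{2b}\sigma=0$ and proves the claim.

Start from \eqref{eq:torus} and apply the claim for $k=n,\dots,1$. Together with \eqref{eq:excision}, this gives $\ord\Theta(M)=\ord\Theta(\Delta^n)\leq6\cdot2^n\varepsilon$. It remains to choose $\varepsilon$ with $6\cdot2^nJ\varepsilon<\eta$.
\end{proof}

For the rest of the paper, fix $\eta<h/2$ and let $L$ be given by Proposition \ref{p:key}. Note that $L$ does not depend on $a$.

\subsection{Heaviness}\label{ss:A}

\begin{proof}[Proof of Theorem \ref{t:main}(A)]
Suppose that $K$ is $a$-heavy and $L$ is not. By Lemma \ref{l:nonheavy}(1), the image of some $T^{c_0}a$ in $H^*\Phi(0*\chi_L)$ is divisible by every power of $T$.

Fix $m$. The function $\chi_L$ is an increasing supremum of smooth non-negative functions which vanish near $L$. For one such function $H$, the image of $T^{c_0}a$ in $H^*\Phi(0*H)$ is already divisible by $T^{2mh+1}$. The cone of $\Phi(-g^{*m}*H)\to\Phi(0*H)$ has order at most $2mh$, so $T^{c_0}a$ vanishes in its cohomology.

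By Proposition \ref{p:key} with $(H_0,H_1)=(0,H)$, the class $T^{c_0+m\eta}a$ vanishes in the cohomology of the cone of $\Phi(-g^{*m}*0)\to\Phi(0)$. Now \eqref{eq:spectral} and the heaviness of $K$ give
\[
-c_0-m\eta\leq c(a;-mg)\leq\max_K(-mg)=-mh .
\]
This is impossible for large $m$.
\end{proof}

\subsection{Superheaviness}\label{ss:B}

\begin{proof}[Proof of Theorem \ref{t:main}(B)]
Suppose that $K$ is $a$-superheavy. We first show that no compact set $A$ disjoint from $L$ is $a$-heavy. Choose $H\colon M\to[0,1]$ supported in $M\setminus L$ and equal to $1$ on $A$. For fixed $m$, put
\[
\mathcal C(B)=\Cone\big(\Phi(B*(-\tfrac{mh}{2}H))\to\Phi(B*0)\big).
\]
The cohomology of this complex is annihilated by $T^{mh}$.

We have $g-h\leq0$ on $M$ and $g-h=0$ on $K$, so $\mu(a;g-h)=0$. Hence there are numbers $c_m=o(m)$ such that $T^{c_m}a$ lifts to $H^*\Phi((g-h)^{*m}*0)$. By (F3), the composite
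\[
\mathcal C\big((g-h)^{*m}\big)\to\mathcal C(0)\to\mathcal C(g^{*m})
\]
is multiplication by $T^{mh}$, so it vanishes in cohomology. Thus $T^{c_m}a$ vanishes in $H^*\mathcal C(g^{*m})$. By Proposition \ref{p:key}, the class $T^{c_m+m\eta}a$ vanishes in $H^*\mathcal C(0)$. By \eqref{eq:spectral},
\[
c\big(a;-\tfrac{mh}{2}H\big)\geq-c_m-m\eta .
\]
Letting $m\to\infty$, we obtain $\mu(a;-H)\geq-2\eta/h>-1=\max_A(-H)$. So $A$ is not $a$-heavy.

Every non-positive function vanishing near $L$ is supported in the interior of such a set $A$. By Lemma \ref{l:nonheavy}(2), its homogenized spectral invariant is zero. By the criterion recalled in Section \ref{ss:heavy}, $L$ is $a$-superheavy.
\end{proof}

\end{document}
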